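# Polynomially subdiffusive fluctuations for directed polymers and first-passage percolation on the lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of a lattice directed polymer of length $n$ deviates from its linear asymptotics by $O(n^\chi)$ for some $\chi<1/2$, with exponential tails. This holds in every dimension, at every temperature including zero, and for every i.i.d. environment with an exponential moment. We prove the same for standard first-passage percolation. This answers Kesten's 1993 question on the variance for weights with an exponential moment. No assumption is made on the limit shape.

## 1. Introduction

Throughout, $d\ge1$, and $\|Y\|_\psi=\inf\{s>0: Ee^{|Y|/s}\le2\}$. This is a norm, $E|Y|\le\|Y\|_\psi$, and $P(|Y|>\lambda\|Y\|_\psi)\le2e^{-\lambda}$. Points of $\mathbb R\times\mathbb R^d$ are written $u=(t(u),z(u))$.

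**Directed polymers.** Let $\mathbb L$ be the lattice generated by the steps $(1,\pm\mathbf e_j)$, $1\le j\le d$, and let $\mathbb L_+=\{(n,x)\in\mathbb L:|x|_1\le n\}$. Let $(\eta_w)_{w\in\mathbb L}$ be i.i.d. real variables. For $v-u\in\mathbb L_+$ put
$$F(u,v)=\frac1\beta\log\sum_{\pi:u\to v}\exp\Big(\beta\sum_{w\in\pi\setminus\{u\}}\eta_w\Big),\qquad F(u)=F(0,u),$$
where the sum is over directed paths. For $\beta=\infty$, $F$ is the maximal path weight (last-passage percolation). Define $F_n$ in the same way using all $n$-step paths from $0$. Let $g(u)=\lim_k EF(ku)/k$.

**Theorem 1.** *Let $\beta\in(0,\infty]$ and $Ee^{a|\eta_0|}<\infty$ for some $a>0$. There are $\chi<1/2$ and $C<\infty$ such that, for all $n\ge1$ and all $(n,x)\in\mathbb L_+$ with $|x|_1<n$,*
$$\|F_n-n\,g(1,0)\|_\psi\le Cn^\chi,\qquad \|F(n,x)-g(n,x)\|_\psi\le \frac{Cn^\chi}{1-|x|_1/n}.$$

In the notation of Liu and Watbled [LW], it follows that $\frac1n\ln W_n(\beta)-p_-(\beta)$ is $O(n^{\chi-1})$ in every $L^p$ and $O(n^{\chi-1}\log n)$ almost surely.

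**First-passage percolation (FPP).** Give the edges of $\mathbb Z^{d+1}$ i.i.d. weights $t_e\ge0$. Let $T(x,y)$ be the infimum of the weights of paths from $x$ to $y$, and let $\mu(x)=\lim_k ET(0,kx)/k$.

**Theorem 2.** *Let $P(t_e=0)<p_c(\mathbb Z^{d+1})$ and $Ee^{at_e}<\infty$ for some $a>0$. There are $\chi<1/2$ and $C<\infty$ such that, for all $x\ne0$,*
$$\|T(0,x)-\mu(x)\|_\psi\le C|x|_1^\chi .$$
*In particular, $\operatorname{Var}T(0,x)=O(|x|_1^{2\chi})$ and $0\le ET(0,x)-\mu(x)\le C|x|_1^\chi$.*

The exponent is not explicit. We do not approach the conjectured planar value $1/3$.

### Previous results

For polymers, [LW] gives exponential concentration on the scale $\sqrt n$ and the convergence rate $\sqrt{\log n/n}$. Alexander and Zygouras [AZ] treated nearly gamma environments. They obtained concentration on the scale $\sqrt{n/\log n}$ and a bias of $O(\sqrt{n/\log n}\,\log\log n)$, and they recorded the conjecture that $\chi<1/2$ for all $\beta$ and $d$. Sublinear variance for Gaussian last-passage percolation is due to Chatterjee [C] and Graham [G]. Power savings were known in special situations, such as weak disorder and exactly solvable planar models [J, S].

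For FPP, Kesten [K] proved $\operatorname{Var}T(0,x)\le C|x|$ and asked for the bound $|x|^{1-\varepsilon}$ ([K, Remark 1]; see also [ADH, Question 13]). The best general bound was $C|x|/\log|x|$, due to Benjamini, Kalai and Schramm [BKS] and extended in [BR, DHS]. The bias was bounded by $C|x|^{1/2}\log|x|$ in [A] and by $C(|x|\log|x|)^{1/2}$ in [Te].

In 2026, power savings were proved for rotationally invariant continuum models, by Basu, Sidoravicius and Sly [BSS] in the plane and by Armstrong and Bou-Rabee [AB] in all dimensions. The latter also report a lattice result under a nondegenerate $C^{2,\alpha}$ condition on $\mu$. They note that this condition is not known for any weight distribution and that Kesten's question remains open.

### Method

As in [BSS, AB], we iterate a gain by a constant factor. As in [AB], the iterated quantity is an exponential moment of the deviation from the limit, and we combine a small low moment with a bounded exponential moment. The gain itself comes from three ingredients that need no curvature.

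1. **Reduction to first-order terms.** It suffices to show, at many scales, that the first-order part of the Hoeffding decomposition over time slabs is small. This is in the spirit of Tsirelson's black noise [Ts].
2. **Insertion of time.** We use a local form of the averaging trick of [BKS]. To move a piece of a geodesic sideways, we insert fresh slabs before and after it. Ekeland's variational principle provides an endpoint at which such insertions barely change the mean.
3. **Adapted coordinates.** John's ellipsoid theorem, applied to an approximate superdifferential of the shape function, gives suitable coordinates for coarse-graining. This resembles Caffarelli's centred sections.

## 2. A variance bound for bounded directed models

Let $(\omega_{i,a})_{i\in\mathbb Z,a\in\mathbb Z^d}$ be i.i.d., with values in any measurable space. We call $(\omega_{i,a})_a$ *layer* $i$. Let $S\subset\mathbb Z^d$ be finite. For $y\in S$, the step from $(i-1,a)$ to $(i,a+y)$ has weight $W_y((\omega_{i,a+b})_{b\in\mathbb Z^d})$, where $W_y$ is measurable.

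A vector is *reachable* if it is a possibly empty sum of vectors $(1,y)$ with $y\in S$. Let $G(u,v)$ be the maximal weight of a path from $u$ to $v$. Put $G(u)=G(0,u)$ and $D(u)=-EG(u)$. The function $D$ is subadditive on reachable vectors.

**Proposition 3.** *Let $N\ge N_0(d)$, $L=(\log N)^5$ and $0\in S\subset[-N^5,N^5]^d$. Assume:*

* *(a) Each $W_y$ takes values in an interval of length $1$.*
* *(b) $D(1,0)\le1$, and $D(w)\ge0$ for reachable $w$ with $t(w)\le3N$.*
* *(c) For each $y\in S$ there is $y'\in S$ with $y_1'\ne0$ and $D(1,y')\le D(1,y)+1$, such that $W_y$ depends only on the coordinates $b$ with $|b_1|\le10|y_1'|$.*

*If $u$ is reachable, $t(u)=N$ and $D(u)\le L\sqrt N$, then there is a reachable $v$ with*
$$t(v)\le N/L,\qquad D(v)\le\sqrt N/L,\qquad \operatorname{Var}G(u+v)\le N/L^2 .$$

**Proof.** *Step 1: the endpoint.* Let $\phi(v)=D(v)+t(v)/\sqrt N$, which is subadditive. Choose $v$ to minimise $D(u+v)+L^2\phi(v)$ among reachable vectors with $t(v)\le2N$. Put $u^*=u+v$ and $Z=G(u^*)$. Comparison with $v=0$ gives $\phi(v)\le\sqrt N/L$ and $D(u^*)\le L\sqrt N$. Comparison with $v+w$ gives
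$$EG(u^*+w)\le EZ+L^2\phi(w)\qquad\text{for reachable $w$ with } t(w)\le N. \tag{1}$$
It remains to bound $\operatorname{Var}Z$. We fix a measurable choice of geodesic from $0$ to $u^*$.

Changing one layer changes any passage value by at most $1$. Call an environment *good* if
$$|G(w,w')+D(w'-w)|\le L\sqrt{t(w'-w)}$$
for all $w,w'\in[0,2N]\times[-2N^6,2N^6]^d$ with $w'-w$ reachable. By the bounded differences inequality, this has probability at least $1-N^{-10}$. If two environments agree outside an interval of $s$ layers, their values of $Z$ differ by at most $s$. If both are good, they differ by at most $2L\sqrt s$.

*Step 2: reduction to first-order terms.* Put $R=\lceil L^6\rceil$, $J=\lceil\log_2R\rceil$ and $\ell_j=R^{9j}$. For large $N$ we have $\ell_J\le\sqrt N$. Let $\mathcal P_j$ be the partition of $\{1,\dots,t(u^*)\}$ into consecutive intervals of length $\ell_j$, the last possibly shorter. Write $E_I$ and $\operatorname{Var}_I$ for expectation and variance over the layers in $I$, with the other layers fixed. Set
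$$\mathcal E_j=\sum_{I\in\mathcal P_j}E\operatorname{Var}_IZ .$$
Then $\mathcal E_0\le2N$, and $\operatorname{Var}Z\le\mathcal E_J$ by the Efron–Stein inequality.

For $I\in\mathcal P_{j+1}$ define
$$U_I(f)=\sum_{B\in\mathcal P_j,\,B\subset I}E\operatorname{Var}_B(E_{I\setminus B}f).$$
Fix the layers outside $I$ and take the orthogonal Hoeffding decomposition $f=\sum_Af_A$, indexed by sets $A$ of blocks $B\subset I$. Then
$$E\operatorname{Var}_If=\sum_{A\neq\emptyset}Ef_A^2,\qquad \sum_{B\subset I}E\operatorname{Var}_Bf=\sum_A|A|\,Ef_A^2,\qquad U_I(f)=\sum_{|A|=1}Ef_A^2 .$$
Hence $U_I(f)\le Ef^2$ and $2\mathcal E_{j+1}\le\mathcal E_j+\sum_IU_I(Z)$. We will prove, for each $j<J$,
$$\sum_{I\in\mathcal P_{j+1}}U_I(Z)\le CL^3N/R. \tag{2}$$
This gives $\operatorname{Var}Z\le2^{1-J}N+CL^3N/R\le N/L^2$, as required.

*Step 3: colours.* Fix $j$. Put $\ell=\ell_j$, $m=R\ell$ and $\Theta=R^2\sqrt m$, so that $R\Theta=\sqrt{\ell_{j+1}}/R$. Partition the layers also into consecutive *medium* intervals of length $m$. Each medium interval is a union of at most $R$ members of $\mathcal P_j$ and lies in one member of $\mathcal P_{j+1}$.

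Call a medium interval $M=(s,s']$ *regular* if every increment of the geodesic between two times of $[s,s']$ has $D\le\Theta-1$. Cut the geodesic at the endpoints of the medium intervals, and at the endpoints of one offending increment in each irregular interval. This gives at most $9N/m$ pieces. In a good environment, their values of $D$ sum to at most
$$-Z+9NL/\sqrt m\le12NL/\sqrt m.$$
Since these values are nonnegative,
$$\sum_MP(M\text{ is irregular})\le\frac{CLN}{R^2m}. \tag{3}$$

Call a reachable $w$ *cheap* if $t(w)\le m$ and $D(w)\le\Theta$. Among pairs of cheap vectors with the same time coordinate, choose $w,w'$ to maximise $\Delta=z_1(w)-z_1(w')$. Write $w-w'=(0,z)$. By (b) and (c) with $y=0$, we have $\Delta\ge1$. Let $b(t)$ be the first spatial coordinate of some cheap vector with time $t$, or $0$ if there is none.

For $i\in M=(s,s']$, give $\omega_{i,a}$ the *colour*
$$\big\lfloor (a_1-b(i-1-s))/\Delta\big\rfloor \bmod R .$$
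Let $x_i$ be the first spatial coordinate of the geodesic at time $i$, and let $\Gamma_M=\lfloor x_s/\Delta\rfloor\bmod R$.

Suppose $M$ is regular. Then $|x_{i-1}-x_s-b(i-1-s)|\le\Delta$ for $i\in M$. If the geodesic takes a step $y$ in $M$, then $(1,y')$ and $(1,0)$ are cheap, so $|y'_1|\le\Delta$. Therefore:

(∗) If $M$ is regular, the weights of the geodesic in $M$ use only colours within distance $11$ of $\Gamma_M$ in $\mathbb Z/R\mathbb Z$.

*Step 4: shifting one interval changes little.* Fix $I\in\mathcal P_{j+1}$. For $0\le k<R$, let $\omega^k_{i,a}=\omega_{i,a+kz}$ if $i\in I$, and $\omega^k_{i,a}=\omega_{i,a}$ otherwise. Put $Z^k=Z(\omega^k)$, which has the law of $Z$.

Build a longer i.i.d. environment as follows. Keep the layers of $\omega$ before $I$. Translate those in $I$ by the space-time vector $Rw'$, and those after $I$ by $R(w+w')$. Fill the two gaps with fresh variables.

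For each $k$, the three parts of the geodesic of $\omega^k$ have copies of the same weight in this environment. To join them, one must cross the gaps with increments
$$kw+(R-k)w'\qquad\text{and}\qquad(R-k)w+kw'.$$
Given $\omega$, each optimal crossing has mean at least $-R\Theta$. Choosing $k$ to maximise $Z^k$ and using (1), we obtain
$$E\max_kZ^k\le EG(u^*+R(w+w'))+2R\Theta\le EZ+6L^2R\Theta .$$
Thus $E|Z^k-Z|=2E(Z^k-Z)^+\le12L^2R\Theta$. By the last part of Step 1,
$$E(Z^k-Z)^2\le24L^3R\Theta\sqrt{\ell_{j+1}}+1\le CL^3\ell_{j+1}/R .$$
So $\bar Z_I=R^{-1}\sum_kZ^k$ satisfies
$$\sum_IU_I(Z-\bar Z_I)\le CL^3N/R. \tag{4}$$

*Step 5: the first-order part of the average.* Let $\mathbf k$ be uniform on $\{0,\dots,R-1\}$ and independent of $\omega$. Fix a medium interval $M\subset I$ and put $\Gamma=\Gamma_M(\omega^{\mathbf k})+\mathbf k\bmod R$. The environment $\omega^{\mathbf k}$ is independent of $\mathbf k$. Hence $\Gamma$ is uniform, even conditionally on the layers outside $I$.

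Let $B\in\mathcal P_j$ with $B\subset M$. Condition on the layers of $\omega$ in $B$ and outside $I$. Let $p_B(r)$ be the conditional probability that $\Gamma=r$, and $q_B$ the conditional probability that $M$ is irregular for $\omega^{\mathbf k}$. The function $f=P(\Gamma=r\mid\omega)$ satisfies $E_If=1/R$ and $U_I(f)\le Ef^2\le1/R$. Consequently,
$$\sum_r\sum_{B\subset M}Ep_B(r)^2\le\sum_r\big(R\cdot R^{-2}+R^{-1}\big)=2. \tag{5}$$

Resample the variables of $\omega$ in $B$ that have colour $r$. Translation by $kz$ adds $k$ to colours. So, by (∗), $Z^{\mathbf k}$ can decrease only if $\Gamma$ is within $11$ of $r$ or $M$ is irregular for $\omega^{\mathbf k}$. If the shifted environments before and after resampling are both good, it decreases by at most $2L\sqrt\ell$. Hence $E_{I\setminus B}\bar Z_I$ decreases by at most
$$2L\sqrt\ell\,\Big(q_B+\sum_{|r'-r|\le11}p_B(r')\Big),$$
plus an error with second moment at most $2\ell^2N^{-10}$.

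Apply the Efron–Stein inequality to the $R$ colour classes, in the form $\operatorname{Var}f\le\sum_rE[((f-f^{(r)})^+)^2]$, where $f^{(r)}$ is the value after resampling class $r$. With (5) and $q_B^2\le q_B$, this gives
$$\sum_{B\subset M}E\operatorname{Var}_B(E_{I\setminus B}\bar Z_I)\le CL^2\ell\,\big(1+R^2P(M\text{ is irregular})\big).$$
Sum over the at most $3N/m$ medium intervals and use (3). We get $\sum_IU_I(\bar Z_I)\le CL^3N/R$. Since $U_I(Z)\le2U_I(\bar Z_I)+2U_I(Z-\bar Z_I)$, this and (4) prove (2). ∎

## 3. Diffusive bounds on many scales improve themselves

We now consider a sequence of rescaled models and suppress its index. The word "eventually" and the deterministic errors $o(1)$ refer to this index tending to infinity **with all other parameters fixed**. In this section, $C$ depends only on $d$. Put
$$\kappa=1/(10d),\qquad u_0=(1,0),\qquad \mathcal K=\{(t,z):|z|\le t\}.$$

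Each model consists of the following data.

* A lattice $\Lambda\subset\mathbb R^{1+d}$ containing $u_0$. It is $o(1)$-dense in $\mathbb R^{1+d}$, and $\Lambda\cap\{t=0\}$ is $o(1)$-dense in $\{t=0\}$. In particular, $t(\Lambda)$ is discrete.
* A convex cone $\mathcal C$ with $\{|z|\le2t\}\subset\mathcal C\subset\{t>0\}\cup\{0\}$.
* A convex, positively homogeneous *cost* $c:\mathcal C\to[0,\infty)$ with
$$c(u_0)=1,\qquad c\ge\kappa|z|\ \text{ on }\mathcal C,\qquad c\le2t\ \text{ on }\mathcal K. \tag{6}$$
* I.i.d. variables $(\eta_w)_{w\in\Lambda}$, and translation-covariant functions $X(u,v)\in[-\infty,\infty)$ of them, for $u,v\in\Lambda$. We write $X(u)=X(0,u)$.

Call $u\in\Lambda$ *$\varepsilon$-admissible* if $u-\varepsilon u_0\in\mathcal C$ and $t(u)\le1/\varepsilon$. Call it *$\varepsilon$-tame* if also $c(u)\le1/\varepsilon$.

We assume (A1). For each fixed $\varepsilon>0$, we also assume that (A2)–(A4) hold eventually, with uniform errors.

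**(A1)** $X(u,v)$ depends only on the $\eta_w$ with $t(u)<t(w)\le t(v)$, and equals $-\infty$ if $v-u\notin\mathcal C$. Also $X(u,u)=0$, $X(u,w)\ge X(u,v)+X(v,w)$, and $EX(u)\le-c(u)$ for $u\in\Lambda\cap\mathcal C$.

**(A2)** For $\varepsilon$-admissible $u$ there is a variable $Y(u)\ge X(u)+c(u)$ with $\|Y(u)\|_\psi\le\sqrt{t(u)}$. If $u$ is $\varepsilon$-tame, then $E[Y(u)-X(u)-c(u)]=o(1)$.

**(A3)** Let $u$ be $\varepsilon$-tame, and let $0=s_0<\dots<s_N=t(u)$ be elements of $t(\Lambda)$ with gaps at least $\varepsilon$. Define
$$\hat X(u)=\sup\Big\{\sum_{i=1}^NX(v_{i-1},v_i):\ v_0=0,\ v_N=u,\ t(v_i)=s_i\Big\}.$$
Then $X(u)\le\hat X(u)+o(1)$ with probability $1-o(1)$.

**(A4)** For $\varepsilon$-tame $u$ and $U\subset\Lambda$, there is $X^U(u)\le X(u)$ depending only on the $\eta_w$ with $w\in U$ and $0<t(w)\le t(u)$. With probability $1-o(1)$, one of the following holds:

* $X^U(u)\ge X(u)-o(1)$;
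* there are $w\in\Lambda\setminus U$ with $0<t(w)\le t(u)$, and $v,v'\in\Lambda$ within $o(1)$ of $w$, such that $X(0,v)+X(v',u)\ge X(u)-o(1)$.

**Theorem 4.** *Under these assumptions:*

* *(i) $E|Y(u_0)|\to0$.*
* *(ii) For each $\theta\ge1$ there are $N$ and times $s_i=i/N+o(1)$ for which $Ee^{\theta\hat X(u_0)}$ is eventually bounded.*

If $w\in\Lambda\cap\mathcal K$, then $w-\frac12t(w)u_0\in\mathcal C$. So (A2) gives, eventually,
$$E|X(w)|\le C\sqrt{t(w)}\qquad(w\in\Lambda\cap\mathcal K,\ \varepsilon\le t(w)\le3). \tag{7}$$

### 3.1 Grids and a maximal inequality

Given fixed $0<\delta\le\ell\le1$, choose $e_0,\dots,e_d\in\Lambda$ with
$$e_0=\ell u_0+o(1),\qquad t(e_j)=0,\quad z(e_j)=\frac{\delta}{4d}\mathbf e_j+o(1)\quad(j\ge1).$$
Define the linear map $\iota(i,a)=ie_0+\sum_ja_je_j$. Put
$$S_\infty=\{y\in\mathbb Z^d:\iota(1,y)-\tfrac\delta4u_0\in\mathcal C\},\qquad c_y=c(\iota(1,y)).$$
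By (6), eventually
$$\sum_{y\in S_\infty}e^{-c_y/4}\le C\delta^{-d}. \tag{8}$$

For $v=\iota(s,a)$ with $(s,a)\in\mathbb R^{1+d}$, let $y(v)=\lfloor a/3+1/2\rfloor$, taken coordinatewise. Let $Q=\{u\in\Lambda:t(u)=0,\ y(u)=0\}$, and define
$$V=\sup\big\{X(u,v)+\tfrac32c_{y(v)}:\ u\in Q,\ v-u\in\mathcal C,\ t(v)\le\tfrac54\ell\big\},$$
$$V'=\sup\{X(v,0):t(v)\ge-\tfrac54\ell\}.$$

**Lemma 5.** *Eventually, every $y(v)$ in the definition of $V$ belongs to $S_\infty$, and for all $\lambda\ge0$,*
$$P(V>\lambda\sqrt\ell)+P(V'>\lambda\sqrt\ell)\le C\delta^{-d}e^{-\lambda/2}.$$

**Proof.** For a pair $(u,v)$ in the definition of $V$, put $\hat v=\iota(2,3y(v))$. Then
$$3\iota(1,y(v))=(u+e_0)+(v-u)+(\hat v-v).$$
The first and last summands lie in $\mathcal K$ and have total time at least $\frac32\ell$. Hence $y(v)\in S_\infty$.

On $\{V>\lambda\sqrt\ell\}$, select a witnessing pair with $t(v)$ minimal, breaking ties by a fixed enumeration. The event that $(u,v)$ is selected depends only on times in $(0,t(v)]$. It is therefore independent of $X(-e_0,u)$ and $X(v,\hat v)$. By (7), with conditional probability at least $1/2$,
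$$X(-e_0,\hat v)+3c_{y(v)}>(\lambda-C)\sqrt\ell+\tfrac32c_{y(v)}.$$
The increment $\hat v+e_0$ is admissible, has cost $3c_{y(v)}$, and has time at most $4\ell$. By (A2),
$$P(V>\lambda\sqrt\ell)\le4\sum_{y\in S_\infty}e^{-(\lambda-C)/2-3c_y/4}.$$
Now use (8). For $V'$, select a witness with maximal time, and extend backwards to $\iota(-2,3y(v))$ and forwards to $e_0$. The same estimate applies. ∎

**Proof of Theorem 4(ii).** Take $N\ge16\theta^2$, $\ell=\delta=1/N$, $s_i=i\,t(e_0)$ for $i<N$, and $s_N=1$. For points $v_i$ as in the definition of $\hat X(u_0)$, put $a_i=y(v_i)$. Then $v_{i-1}\in\iota(i-1,3a_{i-1})+Q$. Whenever the left side is finite,
$$X(v_{i-1},v_i)\le V_{i,a_{i-1}}-\tfrac32c_{a_i-a_{i-1}}.$$
Here $V_{i,a}$ is the translate of $V$ by $\iota(i-1,3a)$, with its supremum restricted to endpoints at time $s_i$. These variables are independent for different $i$. Summing over the sequences $(a_i)$ gives
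$$Ee^{\theta\hat X(u_0)}\le\Big(Ee^{\theta V}\sum_{y\in S_\infty}e^{-3\theta c_y/2}\Big)^N .$$
Since $\theta\sqrt\ell\le1/4$, this is bounded by Lemma 5 and (8). ∎

### 3.2 Forcing paths through a grid

A *grid path* is a sequence $0=q_0,\dots,q_N$ with $q_i-q_{i-1}=\iota(1,y_i)$ and $y_i\in S_\infty$. In the next lemma we reach the grid by inserting time. This avoids any use of continuity of $c$ in the direction that the path happens to follow.

**Lemma 6.** *Fix $\varepsilon,N,\delta$ and $\alpha\in(0,1)$. Let $u$ be $\varepsilon$-tame with $t(u)\to t_*$, and suppose $\ell=t_*/N+2\delta\le1$. Eventually there are a deterministic $\bar u\in\mathbb Z^{1+d}$ with $t(\bar u)=N$ and $|\iota\bar u-u|\le3N\delta$, and a coupling with a copy $X'$ of the model, such that the following holds. With probability at least $1-\alpha$, some grid path to $\iota\bar u$ satisfies*
$$X(u)\le\sum_iX'(q_{i-1},q_i)+\frac{CN\sqrt\delta}{\alpha},\qquad \sum_ic_{y_i}\le C_{\varepsilon,\alpha}\big(1+N\sqrt\ell\log(2/\delta)\big).$$

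**Proof.** Apply (A3) with $s_i=it_*/N+o(1)$. With probability $1-o(1)$, it provides points $v_i$, which we choose as functions of $\eta$, with $X(u)\le\sum_iX(v_{i-1},v_i)+o(1)$.

Choose $p_i\in\Lambda$ with $p_i=(2i-1)\delta u_0+o(1)$. Translate the environment in $s_{i-1}<t\le s_i$ by $p_i$. Up to $o(1)$, it then occupies the times between $(i-1)\ell+\delta$ and $i\ell-\delta$. Fill all remaining sites with fresh variables. This defines $X'$.

Let $q_i\in\iota(\{i\}\times\mathbb Z^d)$ have spatial coordinate nearest to $z(v_i)$. Then $q_0=0$, and $q_N=:\iota\bar u$ is deterministic and within $3N\delta$ of $u$. The connecting increments, from $q_{i-1}$ to $v_{i-1}+p_i$ and from $v_i+p_i$ to $q_i$, lie in $\mathcal K$ and have time $\delta+o(1)$. Hence $(q_i)$ is a grid path.

The connections use only fresh variables. By (7), the absolute values of their $X'$-values have total mean at most $CN\sqrt\delta$. Superadditivity and Markov's inequality give the first assertion, outside an event of probability $\alpha/2$.

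By independence, (A2) and (8),
$$E\sum_{\text{grid paths}}\exp\Big(\frac1{2\sqrt\ell}\sum_i\big(X'(q_{i-1},q_i)+\tfrac12c_{y_i}\big)\Big)\le(C\delta^{-d})^N .$$
So, outside an event of probability $\alpha/4$, every grid path satisfies
$$\tfrac12\sum_ic_{y_i}\le-\sum_iX'(q_{i-1},q_i)+2\sqrt\ell\,\big(N\log(C\delta^{-d})+\log(4/\alpha)\big).$$
Finally, (A2) gives $X(u)\ge-C_{\varepsilon,\alpha}$ outside an event of probability $\alpha/4$. Together with the first assertion, these bounds give the second. ∎

### 3.3 Upper deviations are small

**Lemma 7.** *Fix $\varepsilon\in(0,1/2)$. Eventually, for every $\varepsilon$-tame $u$ there is a deterministic $u'\in\Lambda\cap\mathcal C$ with $|u'-u|\le\varepsilon$ and*
$$P\big(X(u)>EX(u')+\varepsilon\big)\le\varepsilon .$$

**Proof.** By passing to a subsequence of putative counterexamples, we may assume $t(u)\to t_*$. Fix $N$ large in terms of $\varepsilon$ and $d$, and put
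$$\delta=N^{-3},\qquad\ell=t_*/N+2\delta,\qquad h=(\log N)^2/\sqrt N,\qquad \pi_N=e^{-(\log N)^{3/2}}.$$
Then $h/\sqrt\ell\ge\frac12\sqrt\varepsilon(\log N)^2$. We construct a model to which Proposition 3 applies.

*The coarse model.* Let $\omega_{i,a}$ be the collection of the $\eta_w$ in the cell $\iota((i-1,i]\times(a+[0,1)^d))$. These collections are i.i.d. Let $S=\{y\in S_\infty:c_y\le N\}$. By (6), $S\subset[-N^5,N^5]^d$. Also $0,\mathbf e_1\in S$, and their costs are at most $3\ell\le h$. The vectors $\iota(1,y)$, $y\in S$, are tame with a parameter depending only on $N$.

For $y\in S$, choose $y'\in S$ to maximise $|y_1'|$ subject to $c_{y'}\le c_y+3h$. Then $y_1'\ne0$, because $\mathbf e_1$ is a candidate. Let $U$ be the union of the cells with $|a_1|\le10|y_1'|$. Let $\Pi_y$ denote truncation to the interval $[-c_y-h,-c_y+h]$. Define
$$X_y=X(\iota(1,y)),\qquad W_y=\frac{\Pi_y\big(X^U(\iota(1,y))\big)-N^{-2}}{5h}.$$
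Conditions (a), (c) and $D(1,0)\le1$ follow directly from the truncation.

*Comparison of means.* We always have
$$5hW_y\le X_y-N^{-2}+(-c_y-h-X_y)^+ .$$
By (A2), the last term eventually has mean at most $\pi_N$. Paths from $0$ of length at most $3N$ can use at most $N^C$ different steps. Summing the errors over all of these and using superadditivity gives
$$5h\,EG(w)\le EX(\iota w)\le-c(\iota w)\qquad(w\text{ reachable},\ t(w)\le3N). \tag{9}$$
In particular, (b) holds.

*Comparison of weights.* We claim that eventually
$$P(5hW_y<X_y-2N^{-2})\le\pi_N. \tag{10}$$
Use Lemma 5, (A2) and (A4). Outside an event of probability $\pi_N$, we have $|X_y+c_y|\le h$, both $V$ and the translate of $V'$ to $\iota(1,y)$ are at most $h$, and one alternative of (A4) holds.

Suppose it is the second. Then
$$-c_y-h-o(1)\le X(0,v)+X(v',\iota(1,y))\le2h-\tfrac32c_{y(v)}.$$
So $c_{y(v)}\le\frac23(c_y+4h)\le\min(N,c_y+3h)$, and therefore $|y(v)_1|\le|y_1'|$. The point $w$ in (A4) is within $o(1)$ of $v$. It thus lies in a cell with $|a_1|\le3|y_1'|+3$, which contradicts $w\notin U$. Hence the first alternative holds, and (10) follows.

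*Conclusion.* Apply Lemma 6 with $\alpha=\varepsilon/4$, and compute $G$ in the copy $X'$. The resulting grid path has total cost at most $C_\varepsilon\sqrt N\log N\le N$, so its steps lie in $S$. In particular, $\bar u$ is reachable. By (10) and a union bound, with probability at least $1-\varepsilon/2$,
$$X(u)\le5hG(\bar u)+C_\varepsilon N^{-1/2}. \tag{11}$$

The Efron–Stein inequality gives $\operatorname{Var}G(w)\le t(w)$. Thus each of the events $X(u)\ge-C_\varepsilon$ and $G(\bar u)\le-D(\bar u)+2\sqrt N$ has probability at least $3/4$. With positive probability both occur together with (11). It follows that
$$D(\bar u)\le C_\varepsilon/h+2\sqrt N\le L\sqrt N.$$

Let $v$ be given by Proposition 3 for $\bar u$. We have $G(\bar u)\le G(\bar u+v)-G(\bar u,\bar u+v)$. The last passage value has mean at least $-\sqrt N/L$ and variance at most $N/L$. By Chebyshev's inequality, with probability at least $1-\varepsilon/2$,
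$$G(\bar u)\le EG(\bar u+v)+C_\varepsilon\sqrt{N/L}.$$
Put $u'=\iota(\bar u+v)$. By (9) and (11), with probability at least $1-\varepsilon$,
$$X(u)\le EX(u')+C_\varepsilon(\log N)^{-1/2}.$$
Finally, $t(\iota v)\le C_\varepsilon/L$, and (6) and (9) give $\kappa|z(\iota v)|\le5hD(v)\le5(\log N)^{-3}$. So $|u'-u|\le\varepsilon$ if $N$ is large. ∎

### 3.4 Proof of Theorem 4(i)

If $u'\in\mathcal C$ and $|u'-u_0|\le\varepsilon$, then $(1+2\varepsilon)u_0-u'$ lies in $\mathcal K$ and has time at most $3\varepsilon$. Subadditivity of $c$ gives $c(u')\ge1-6\varepsilon$. Lemma 7 therefore shows that $(X(u_0)+1)^+\to0$ in probability. By (A2), the convergence also holds in $L^1$. It now suffices to prove
$$\liminf EX(u_0)\ge-1. \tag{12}$$
For this we use a version of Alexander's convex hull argument [A].

Fix a large integer $k$. By (A2), $X(ku_0)\ge-k-C\sqrt k$ with probability at least $3/4$. Apply Lemma 6 to $ku_0$ with $N=k^2$, $\delta=k^{-4}$ and $\alpha=1/4$.

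The grid paths that satisfy the cost bound of Lemma 6 use a number of steps bounded in terms of $k$. All these steps are tame with a parameter depending only on $k$. Apply Lemma 7 to each of them, with $\varepsilon\le k^{-4}$ so small that the total failure probability is below $1/4$.

All these events occur together with positive probability. We conclude that there exist vectors $u_1,\dots,u_N\in\Lambda\cap\mathcal C$ with
$$0<t(u_i)\le2/k,\qquad\Big|\sum_iu_i-ku_0\Big|\le4k^{-2},\qquad\sum_iEX(u_i)\ge-k-C\sqrt k .$$

Put $w=\frac{k-1}{k^2}\sum_iu_i$. Then $u_0-w=u_0/k+O(k^{-3})\in\mathcal K$. Maximise $\sum_i\lambda_iEX(u_i)$ subject to $\lambda_i\ge0$ and $\sum_i\lambda_iu_i=w$. The maximum is at least $-1-C/\sqrt k$. It is attained at a vertex of the constraint polytope, where at most $d+1$ of the $\lambda_i$ are nonzero. Writing $\{\cdot\}$ for the fractional part, set
$$r=u_0-\sum_i\lfloor\lambda_i\rfloor u_i=(u_0-w)+\sum_i\{\lambda_i\}u_i\in\Lambda .$$
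Then $t(r)\le C/k$ and
$$c(r)\le3/k-\sum_i\{\lambda_i\}EX(u_i)\le C.$$
So $r$ is tame with a parameter depending only on $k$. By superadditivity and (A2),
$$EX(u_0)\ge\sum_i\lfloor\lambda_i\rfloor EX(u_i)-c(r)-\sqrt{t(r)}-o(1)\ge-1-C/\sqrt k-o(1).$$
Since $k$ is arbitrary, (12) follows. ∎

## 4. Adapted coordinates and the iteration

### 4.1 Coordinates

**Lemma 8.** *Let $\mathcal D\subset\mathbb R^d$ be compact and convex, $\bar g$ a concave function on $\mathcal D$, $v_0$ an interior point, and $a>0$. Put*
$$H=\{h:\ \bar g(v)\le\bar g(v_0)+a+h\cdot(v-v_0)\text{ for all }v\in\mathcal D\}.$$
*There are $h_0\in H$ and an invertible matrix $A$ such that $\varphi(v)=\bar g(v_0)+a+h_0\cdot(v-v_0)-\bar g(v)$ satisfies:*

1. *$\varphi(v)\ge\kappa a|A(v-v_0)|$ on $\mathcal D$.*
2. *If $|Az|\le2$, then $v_0+z\in\mathcal D$ and $\varphi(v_0+z)\le2a$.*
3. *$|(h-h_0)\cdot z|\le a|Az|/10$ for all $h\in H$ and all $z$, and $\kappa a\|A\|\le\operatorname{diam}H$.*

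**Proof.** Let $h_*$ be a supergradient of $\bar g$ at $v_0$. The set $H$ is compact and convex, and it contains a neighbourhood of $h_*$. By John's theorem, there are $h_0$ and a centred ellipsoid $\mathsf E$ with $h_0+\mathsf E\subset H\subset h_0+d\,\mathsf E$. Choose $A$ so that $\max_{e\in\mathsf E}e\cdot z=\kappa a|Az|$. This gives 1 and 3.

For 2, let $f(z)=\bar g(v_0)+h_*\cdot z-\bar g(v_0+z)$ on $\mathcal D-v_0$. This function is convex and nonnegative, with $f(0)=0$. So $B=\{f\le a/2\}$ is a convex neighbourhood of $0$.

Suppose $|Az|\le2$ and $z\notin B$. Then there is $b$ with $b\cdot z\ge1$ and $b\cdot z'\le1$ for all $z'\in B$. By convexity, $b\cdot z'\le\max(1,2f(z')/a)$ on $\mathcal D-v_0$. Hence $h_*-\frac a2b\in H$. Applying 3 to this point and to $h_*$ gives $a/2\le2a/5$, a contradiction. Thus $z\in B$, and
$$\varphi(v_0+z)=f(z)+a+(h_0-h_*)\cdot z\le2a.\qquad∎$$

We apply the lemma as follows. Let $g$ be concave and positively homogeneous on the cone $\mathcal C_0$ over $\{1\}\times\mathcal D$. Given a target $(\bar n,\bar nv_0)$ and a scale $\bar\sigma\le\bar n$, take $\bar g=g(1,\cdot)$ and $a=\bar\sigma/\bar n$. Define the linear maps
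$$\mathsf P(m,y)=m(\bar g(v_0)+a)+h_0\cdot(y-mv_0),\qquad\Phi(m,y)=\frac1{\bar n}\big(m,A(y-mv_0)\big),$$
and set
$$\mathcal C=\Phi\mathcal C_0,\qquad c\circ\Phi=(\mathsf P-g)/\bar\sigma. \tag{13}$$
The target is mapped to $u_0$. Lemma 8 gives $\{|z|\le2t\}\subset\mathcal C$ and (6).

Suppose also that $\mathcal D$ and $\bar g$ are bounded by constants, and that $\mathcal D$ contains a ball of radius $\rho/C$ about $v_0$, where $\rho\le1$. Then $\operatorname{diam}H\le C/\rho$, and so
$$\|\Phi\|\le C/(\rho\bar\sigma). \tag{14}$$

### 4.2 The iteration

From now on, constants may depend on the model. We use the following common notation for $u\ne0$.

* For polymers and $u=(n,x)\in\mathbb L_+$, put $\langle u\rangle=n$, $\rho(u)=\max(1-|x|_1/n,\,1/n)$ and $\Xi(u)=F(u)-g(u)$.
* For FPP, put $\langle u\rangle=|u|_1$, $\rho(u)=1$ and $\Xi(u)=\mu(u)-T(0,u)$.

Sections 5 and 6 establish, for each model, the a priori bound
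$$\|\Xi(u)\|_\psi\le C\langle u\rangle^{1/2}\log^2(\langle u\rangle+1) \tag{15}$$
and the following statement.

**Proposition 9.** *There are $K\ge2$ and $n_0$ with the following property. Let $n=\langle u\rangle\ge n_0$, $\rho(u)\ge n^{-0.1}$ and $\sigma\ge n^{0.49}$. Suppose that*
$$\|\Xi(u')\|_\psi\le\sigma\sqrt{\langle u'\rangle/n}\quad\text{whenever } n/K\le\langle u'\rangle\le Kn\text{ and }\rho(u')\ge\rho(u)/K. \tag{16}$$
*Then $\|\Xi(u)\|_\psi\le\sigma/4$.*

**Proof of Theorems 1 and 2.** Choose $\gamma\in(0,0.01]$ with $K^{21\gamma}\le2$. For $\zeta>0$ and $n=\langle u\rangle$, put
$$\Sigma(u)=\sqrt n\,\big[(n\rho(u)^{20})^{-\gamma}+\zeta n^\gamma\big],\qquad B=\max\Big(1,\sup_u\frac{\|\Xi(u)\|_\psi}{\Sigma(u)}\Big).$$
By (15), $B<\infty$.

If $n<n_0$ or $\rho(u)<n^{-0.1}$, then (15) bounds the ratio by a constant $C$ independent of $\zeta$. (In the second case, $\Sigma(u)\ge n^{1/2+\gamma}$.) For all other $u$, (16) holds with $\sigma=2B\Sigma(u)$, so the ratio is at most $B/2$. Hence $B\le\max(C,B/2)$, and so $B\le C$. Letting $\zeta\to0$ gives
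$$\|\Xi(u)\|_\psi\le Cn^{1/2-\gamma}/\rho(u).$$
This proves Theorem 2 and the point-to-point part of Theorem 1.

For $F_n$, note that
$$\max_xF(n,x)\le F_n\le\max_xF(n,x)+C\log(n+1).$$
The function $g$ is concave (see Section 5), so it is Lipschitz near $(1,0)$. Choosing $x\in\{0,\mathbf e_1\}$ therefore controls the lower deviations of $F_n$. For the upper deviations, use
$$F(n,x)\le F(3n,x)-F\big((n,x),(3n,x)\big).$$
Symmetry and concavity give $g(3n,x)\le3n\,g(1,0)$. Hence $\|(F(n,x)-n\,g(1,0))^+\|_\psi\le Cn^{1/2-\gamma}$ for every $x$. Taking the maximum over $x$ costs a factor $C\log(n+1)$. So Theorem 1 holds with $\chi=(1-\gamma)/2$. ∎

We prove Proposition 9 by contradiction. If it fails, there is a sequence of counterexamples with $K\to\infty$ and $n\to\infty$. By (15), eventually $n^{0.49}\le\sigma\le n^{0.51}$. We show that $\|\Xi(u)\|_\psi/\sigma\to0$ along any such sequence.

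## 5. Directed polymers

**The shape function.** The function $f=EF$ is superadditive on $\mathbb L_+$. Since there are at most $(2d)^{t(u)}$ paths to $u$, the moment assumption gives $|f(u)|\le Ct(u)$. On $\mathcal C_0=\{(m,y):|y|_1\le m\}$, the formula
$$g(u)=\sup\Big\{\sum_i\lambda_if(u_i):\ \lambda_i\ge0,\ u_i\in\mathbb L_+\setminus\{0\},\ \sum_i\lambda_iu_i=u\Big\}$$
defines a concave homogeneous function with $|g|\le Ct$. It agrees with $\lim_kf(ku)/k$ on $\mathbb L_+$. Indeed, for a fixed finite family $(u_i)$, the maximum is attained at rational $\lambda_i$, and superadditivity applies.

**Proof of (15).** Let $t(u)=n$, and let $M_i$ be the maximum of $|\eta|$ over the reachable sites at time $i$. Reveal the layers in order. The $i$th martingale difference $V_i$ of $F(u)$ satisfies $|V_i|\le M_i+EM_i$. For $s=C\log(n+1)$, it follows that $E[e^{|V_i|/s}\mid\text{past}]\le2$. Under this condition, [LW, Theorem 2.1] gives
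$$E\exp\Big(\pm\frac\theta s\sum_iV_i\Big)\le\exp\Big(\frac{2n\theta^2}{1-\theta}\Big)\qquad(0<\theta<1).$$
Taking $\theta=1/(2\sqrt n)$ yields
$$\|F(u)-f(u)\|_\psi\le C\sqrt n\log(n+1). \tag{17}$$

Let $\Delta(n)=\max\{g(u)-f(u):u\in\mathbb L_+,\ t(u)\le n\}$. Take $n\ge2d+2$, $m=\lfloor n/(2d+2)\rfloor$ and $t(u)\le n$. Let $V$ be the maximum of $\sum_w\lambda_wf(w)$ over representations $u=\sum_w\lambda_ww$ with $\lambda_w\ge0$, $w\in\mathbb L_+$ and $t(w)=m$.

Cut paths from $0$ to $kmu$ at the multiples of $m$. There are at most $(2m+1)^{dkn}$ sequences of cutting points. For each sequence, the pieces are independent and their means sum to at most $kmV$. By (17) and the exponential-moment bound for a maximum,
$$f(kmu)\le kmV+Ckn\sqrt m\log^2(m+1).$$
Hence $g(u)\le V+C\sqrt n\log^2(n+1)$.

The maximum $V$ is attained with at most $d+1$ nonzero coefficients. The remainder $r=u-\sum_w\lfloor\lambda_w\rfloor w$ then belongs to $\mathbb L_+$, has time at most $n/2$, and satisfies $g(r)\ge\sum_w\{\lambda_w\}f(w)$. So $f(u)\ge V-\Delta(n/2)$. We obtain
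$$\Delta(n)\le\Delta(n/2)+C\sqrt n\log^2(n+1).$$
Iterating this and using (17) proves (15). ∎

**Proof of Proposition 9 for polymers.** Use (13) with target $u$ and $\bar\sigma=\sigma$. Put $\Lambda=\Phi\mathbb L$ and
$$X(\Phi v,\Phi w)=\big(F(v,w)-\mathsf P(w-v)\big)/\sigma,$$
with value $-\infty$ if there is no path. By (14), $\|\Phi\|\to0$, which gives the density conditions. We check the four assumptions.

* (A1) is immediate.
* If $\Phi(m,y)$ is $\varepsilon$-admissible, then $\varepsilon n\le m\le n/\varepsilon$ and $m-|y|_1\ge\varepsilon n\rho(u)$. So (16) eventually applies, and it gives (A2) with $Y=X+c$.
* (A3) holds deterministically, since there are only polynomially many choices of cutting points and $\log n=o(\sigma)$.
* For (A4), define $X^U$ using the paths whose vertices after the first are mapped into $U$. Either these paths carry half of the partition function, or the paths through some single vertex outside $U$ carry a fraction at least $n^{-C}$. In the second case, take $v=v'=w$ to be that vertex. If $\beta=\infty$, consider an optimal path instead.

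Let $Y=Y(u_0)=\Xi(u)/\sigma$. By Theorem 4, $Y\to0$ in $L^1$, and $Ee^{\theta Y}$ is eventually bounded for each $\theta\ge1$.

For the other tail, fix $N\ge2\theta^2$ and split $u_0$ into $N$ lattice increments $w_i=u_0/N+o(1)$. Let $-\xi_i$ be the values of $X$ on these successive increments. The $\xi_i$ are independent, and
$$-Y\le\sum_i\xi_i. \tag{18}$$
By (A2), $Ee^{\theta\xi_i}\le2e^{\theta c(w_i)}$. Hence $Ee^{\theta|Y|}$ is eventually bounded for every $\theta$. Uniform integrability gives $Ee^{\theta|Y|}\to1$ for every $\theta$, so $\|Y\|_\psi\to0$. ∎

## 6. First-passage percolation

Under the hypotheses of Theorem 2, we use three known facts (see [ADH]).

* $\mu$ is a norm that is invariant under the lattice symmetries.
* For $|x|_1\ge2$, we have $\mu(x)\le ET(0,x)\le\mu(x)+C|x|_1^{1/2}\log|x|_1$ [A].
* For $0\le s\le|x|_1/C$, we have $P(|T(0,x)-ET(0,x)|\ge s)\le Ce^{-s^2/(C|x|_1)}$ [Ta].

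For larger deviations, use monotonicity in $s$ and the fact that $T(0,x)$ lies between $0$ and the weight of a fixed path of $|x|_1$ edges. We obtain, for $s\ge C|x|_1^{1/2}\log(|x|_1+1)$,
$$P(|T(0,x)-\mu(x)|\ge s)\le C\exp\big(-C^{-1}\min(s^2/|x|_1,\,s)\big). \tag{19}$$
This implies (15). Now consider a sequence of counterexamples to Proposition 9, with targets $x$ and $n=|x|_1$.

### 6.1 A time coordinate

Choose a linear form $\mathsf P_*(y)=\sum_jp_jy_j$ with $\mathsf P_*\le\mu$ and $\mathsf P_*(x)=\mu(x)$. After reflections, we may assume all $p_j\ge0$. The *excess* $\mathsf e=\mu-\mathsf P_*$ is nonnegative and subadditive.

Fix $b>0$ with $\mu\ge2b|\cdot|_1$. The set $I=\{j:p_j\ge b\}$ is nonempty, since $\mathsf P_*(x)\ge2b|x|_1$. Define $\tau(y)=\sum_{j\in I}y_j$. Along any edge, $\tau$ changes by at most $1$.

Reflection symmetry gives $\mu(y)\ge\sum_jp_j|y_j|$, and hence $\sum_{j\in I}|y_j|\le\tau(y)+\mathsf e(y)/b$. Also
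$$2b|y|_1\le\mu(y)\le\mathsf e(y)+\mu(\mathbf e_1)\sum_{j\in I}|y_j|+b|y|_1 .$$
So there is $C_1\ge1$, independent of $x$, with
$$|y|_1\le C_1\big(\tau(y)^++\mathsf e(y)\big). \tag{20}$$

Replace one coordinate in $I$ by $\tau$, and regard it as time. This identifies $\mathbb Z^{d+1}$ with $\mathbb Z\times\mathbb Z^d$; the norm $|\cdot|_1$ still refers to the original coordinates. Apply (13) with target $x$ and
$$\mathcal C_0=\{y:|y|_1\le2C_1\tau(y)\},\qquad g=-\mu,\qquad\bar n=\tau(x)\in[n/C_1,n],\qquad\bar\sigma=\sqrt{2C_1}\,\sigma .$$
By (20), the direction of $x$ stays a fixed distance from the boundary of the cone. So (14) gives $\|\Phi\|\to0$.

The form $-\mathsf P_*$ gives a supergradient of $\bar g$ at $v_0$, which belongs to $H$. Part 3 of Lemma 8 therefore yields
$$|(\mathsf P+\mathsf P_*)(y)|\le2\bar\sigma|\Phi y|. \tag{21}$$
Since $\mathsf e=\bar\sigma\,c\circ\Phi-(\mathsf P+\mathsf P_*)$ on $\mathcal C_0$, we get
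$$\mathsf e(y)\le C_\varepsilon n^{0.51}\qquad\text{whenever $\Phi y$ is $\varepsilon$-tame.} \tag{22}$$

### 6.2 Removing backtracking

A *bridge* from $v$ to $w$ is a path whose vertices after the first all satisfy $\tau(v)<\tau\le\tau(w)$. Let $T^{\rm b}(v,w)\in[0,\infty]$ be the infimum of the weights of bridges.

Let $\mathcal G$ be the event that, in $[-n^2,n^2]^{d+1}$, every edge has weight at most $n^{0.03}$ and all vertices $v,w$ satisfy
$$|T(v,w)-\mu(w-v)|\le n^{0.03}|w-v|_1^{1/2}.$$
By (19), $P(\mathcal G^c)\le\exp(-n^{0.03}/C)$ for large $n$. Two consequences hold on $\mathcal G$.

First, a path of weight at most $s\in[n^{0.1},n^{1.1}]$ that starts within $n^{1.5}$ of the origin stays within $Cs$ of its starting point. In particular, the geodesics used below exist.

Second, let $|v|_1,|w|_1\le n^{1.01}$. If $q$ precedes $q'$ on a path from $v$ to $w$ of weight at most $T(v,w)+n^{1/2}$, then
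$$\mathsf e(q-v)+\mathsf e(q'-q)+\mathsf e(w-q')\le\mathsf e(w-v)+n^{0.54}. \tag{23}$$
Indeed, replacing each of the four passage times by $\mu$ costs at most $Cn^{0.535}$, and the linear terms cancel.

**Lemma 10.** *On $\mathcal G$, for large $n$, suppose that $|v|_1,|w|_1\le n^{1.01}$, $\tau(w-v)\ge n^{0.7}$ and $\mathsf e(w-v)\le n^{0.55}$. Then $w-v\in\mathcal C_0$ and $T^{\rm b}(v,w)\le T(v,w)+n^{0.45}$.*

**Proof.** The first assertion follows from (20). On a geodesic from $v$ to $w$, let $q$ be the last vertex at level $\tau(v)+1$. Let $q'$ be the first later vertex at level $\tau(w)$. The part between them lies in the required slab. By (20) and (23), $|q-v|_1$ and $|w-q'|_1$ are at most $Cn^{0.55}$.

Let $\mathbf f$ be a unit lattice vector with $\tau(\mathbf f)=1$, and let $r=\lceil n^{0.4}\rceil$. Replace the part from $v$ to $q$ by three pieces:

1. the straight path from $v$ to $v+r\mathbf f$;
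2. a chain of geodesics from $v+r\mathbf f$ to $q+r\mathbf f$, through at most $Cn^{0.17}$ lattice points that follow the segment within $O(1)$ and are spaced at most $n^{0.38}$ apart;
3. the straight path from $q+r\mathbf f$ to $q$.

Each geodesic in the chain has diameter $O(n^{0.38})$, so it stays in the slab. The total weight of the three pieces is at most
$$\mu(q-v)+Cn^{0.17}n^{0.22}+2rn^{0.03}\le T(v,q)+Cn^{0.43}.$$
Treat the part from $q'$ to $w$ in the same way, using $-\mathbf f$. ∎

### 6.3 Proof of Proposition 9 for FPP

Assign each edge to its endpoint with larger $\tau$, breaking ties lexicographically. Let $\eta_{\Phi w}$ be the vector of weights assigned to $w$. These vectors are i.i.d. on $\Lambda=\Phi\mathbb Z^{d+1}$. Define
$$X(\Phi v,\Phi w)=-\frac{T^{\rm b}(v,w)+\mathsf P(w-v)}{\bar\sigma}\quad(w-v\in\mathcal C_0),\qquad Y(\Phi y)=\frac{\mu(y)-T(0,y)}{\bar\sigma},$$
with $X=-\infty$ outside the cone.

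**(A1).** A bridge uses only edges assigned to its vertices after the first. Concatenations of bridges are bridges, $\mathcal C_0$ is a convex cone, and $ET^{\rm b}\ge ET\ge\mu$.

**(A2).** Clearly $Y\ge X+c$. If $\Phi y$ is admissible, then $\tau(y)\le|y|_1\le2C_1\tau(y)$. So (16) eventually applies and gives $\|Y(\Phi y)\|_\psi\le\sqrt{t(\Phi y)}$.

If $\Phi y$ is tame, then (22) and Lemma 10 give $T^{\rm b}(0,y)-T(0,y)\le n^{0.45}$ on $\mathcal G$. There is also a deterministic bridge with $O_\varepsilon(n)$ edges: go up to the middle of the slab, move within two adjacent levels, and go up again. By Cauchy–Schwarz, $E[T^{\rm b}(0,y);\mathcal G^c]\to0$.

**(A3).** Cut a geodesic from $0$ to $y$ at its first visits to the prescribed levels. By (22) and (23), Lemma 10 applies to every piece. On $\mathcal G$ we obtain the stronger bound
$$Y(\Phi y)-c(\Phi y)\le\hat X(\Phi y)+o(1). \tag{24}$$

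**(A4).** Define $X^U$ using the bridges whose vertices after the first are mapped into $U$. On $\mathcal G$, take a bridge from $0$ to $y$ of weight at most $T^{\rm b}(0,y)+1$. If it is one of these bridges, the first alternative holds.

Otherwise it contains a vertex $w$ with $\Phi w\notin U$ and $0<\tau(w)\le\tau(y)$. By (22), Lemma 10 and (23), $\mathsf e(w)+\mathsf e(y-w)\le2n^{0.54}$. Let $p$ be a lattice vector within $O(1)$ of $n^{-0.2}x$. Then
$$\mathsf e(p)=O(1),\qquad\tau(p)\ge n^{0.7},\qquad\Phi p=o(1),$$
and $\mu(p)+\mathsf P(p)=o(\bar\sigma)$ by (21). Lemma 10 applies to the pairs $(0,w+p)$ and $(w-p,y)$. With the triangle inequality, it gives
$$T^{\rm b}(0,w+p)+T^{\rm b}(w-p,y)\le T^{\rm b}(0,y)+2\mu(p)+Cn^{0.45}.$$
This is the second alternative, with $v=\Phi(w+p)$ and $v'=\Phi(w-p)$.

**Conclusion.** Let $Y=Y(u_0)=\Xi(x)/\bar\sigma$. Theorem 4(i) gives $Y\to0$ in $L^1$. Fix $\theta\ge1$ and put $\lambda_n=n^{0.025}$, so that $e^{\theta\lambda_n}P(\mathcal G^c)\to0$.

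For the upper tail, (24) and Theorem 4(ii) show that $Ee^{\theta(Y\wedge\lambda_n)}$ is eventually bounded.

For the lower tail, use the independent variables $\xi_i$ of (18). That inequality remains valid because $Y\ge X(u_0)+1$, and it gives
$$(-Y)\wedge\lambda_n\le\sum_i(\xi_i^+\wedge\lambda_n).$$
On $\mathcal G$, Lemma 10 gives $\xi_i\le c(w_i)+|Y_i|+o(1)$, where $Y_i$ is a translate of $Y(w_i)$ and $\|Y_i\|_\psi\le1/\theta$. Hence each $Ee^{\theta(\xi_i^+\wedge\lambda_n)}$ is eventually bounded. It follows that $Ee^{\theta(|Y|\wedge\lambda_n)}$ is eventually bounded.

Finally, (19) gives $P(|Y|\ge\lambda)\le C\exp(-\lambda n^{0.005}/C)$ for $\lambda\ge\lambda_n$, so the truncation can be removed. Thus $Ee^{\theta|Y|}$ is eventually bounded for every $\theta$. As in Section 5, $\|Y\|_\psi\to0$. This proves Proposition 9 for FPP and completes the proof of Theorem 2. ∎
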